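\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Dec}{\operatorname{Dec}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Lossless critical Strichartz estimates on flat tori]{Lossless critical Strichartz estimates on flat tori up to almost unit time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a flat torus of any dimension $d$, the critical $L^{2(d+2)/d}$ Strichartz estimate for data of frequency at most $\lambda$ holds without loss on time intervals of length $\lambda^{-\eps}$, for every $\eps>0$. The proof adapts the splitting by heights which Xi and Zhang \cite{XZ}, following Sogge \cite{So} and Bourgain \cite{B91}, used for critical eigenfunction restriction estimates. This method handles superpositions of focusing waves with controlled coefficients. An iteration over frequency scales then splits arbitrary data into such a superposition and a remainder small enough to absorb the loss in the decoupling theorem of Bourgain and Demeter \cite{BD}. On the circle, using the theorem of Guth, Maldague and Wang \cite{GMW}, we reach intervals of length $(\log\lambda)^{-C}$, which is optimal apart from the value of $C$.
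\end{abstract}

\maketitle

\section{Introduction}
Let $\T=\R^d/\Gamma$ be a flat torus of dimension $d\ge1$, where $\Gamma$ is an arbitrary lattice, and let $\Delta$ be its Laplacian. Put
\[p=\frac{2(d+2)}d.\]
For $\lambda\ge4$ and $0<T\le1$, let $K(\lambda,T)$ be the smallest constant such that
\begin{equation}\label{K}
\|e^{it\Delta}f\|_{L^p([0,T]\times\T)}\le K(\lambda,T)\,\|f\|_{L^2(\T)}
\end{equation}
for all $f$ whose frequencies have length at most $\lambda$.

On $\R^d$, the theorem of Strichartz \cite{Str} gives the corresponding inequality for all times, with a constant independent of the frequency. The periodic problem goes back to Bourgain \cite{B93}, who proved
\begin{equation}\label{BD}
K(\lambda,1)\le C_\eps\lambda^\eps
\end{equation}
on the standard tori of dimensions one and two. The general case follows from the decoupling theorem of Bourgain and Demeter \cite{BD}. For $d=1$, Guth, Maldague and Wang \cite{GMW} replaced $\lambda^\eps$ by a power of $\log\lambda$, and Guo, Li and Yung \cite{GLY} lowered that power.

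The exponent $p$ is critical. For larger exponents, the factor $\lambda^\eps$ can be removed from the scale invariant estimates on rectangular tori, by work of Bourgain \cite{B93} and of Killip and Vi\c san \cite{KV}. At $p$ some loss is necessary, because a wave that focuses once refocuses partially at rational times. On the circle, Bourgain \cite{B93} showed that $K(\lambda,1)^6\ge c\log\lambda$. Cutting $[0,1]$ into intervals of length $T$ gives
\begin{equation}\label{lower}
K(\lambda,T)^6\ge c\,T\log\lambda,\qquad d=1.
\end{equation}

This leads to the problem of deciding for how long the estimate is \emph{lossless}, that is, for which $T=T(\lambda)$ the constant $K(\lambda,T)$ stays bounded. Burq, G\'erard and Tzvetkov \cite{BGT} proved, on every compact manifold, that
\begin{equation}\label{BGT}
K(\lambda,\lambda^{-1})\le C.
\end{equation}
After time $\lambda^{-1}$ the waves wrap around the manifold. Huang and Sogge \cite{HS} reached time $\lambda^{-1}\log\lambda$ under the assumption of nonpositive curvature. On the circle, McConnell \cite{Mc} related the problem to lattice points in thin annuli. Recently Quinn \cite{Q} obtained lossless short time estimates on rectangular tori of all dimensions. See also Pezzi \cite{Pe} for the analogous question about spectral projections. The complete answer is known on the square two-dimensional torus, where Herr and Kwak \cite{HK} used the Szemer\'edi--Trotter theorem to prove
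\begin{equation}\label{HK}
K\big(\lambda,(\log\lambda)^{-1}\big)\le C.
\end{equation}
Their argument counts rectangles in $\mathbb Z^2$ and depends on the equality $p=4$. Outside that setting, as far as we know, lossless estimates have been confined to intervals shrinking like a fixed power of $\lambda$.

We show that any power will do, on every flat torus.

\begin{theorem}\label{thm1}
Let $\T$ be a flat torus of dimension $d\ge1$. There is a number $c=c(d)>0$ such that for every $\eps>0$,
\begin{equation}\label{main}
K(\lambda,T)\le C_{\eps,\Gamma}\,(1+T^c\lambda^\eps),\qquad \lambda\ge4,\quad 0<T\le1.
\end{equation}
In particular, for every $\eps>0$ and every $f$ with frequencies of length at most $\lambda$,
\begin{equation}\label{lossless}
\|e^{it\Delta}f\|_{L^p([0,\lambda^{-\eps}]\times\T)}\le C_{\eps,\Gamma}\|f\|_{L^2(\T)}.
\end{equation}
The same bound holds in $L^a_tL^b_x$ whenever $\frac2a+\frac db=\frac d2$ and $p\le a\le\infty$.
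\end{theorem}

In dimension one the interval can be taken logarithmically short.

\begin{theorem}\label{thm2}
Let $d=1$. There is an absolute constant $C_*$ such that for every $f$ with frequencies of length at most $\lambda$,
\begin{equation}
\|e^{it\Delta}f\|_{L^6([0,(\log\lambda)^{-C_*}]\times\T)}\le C_\Gamma\|f\|_{L^2(\T)}.
\end{equation}
\end{theorem}

By \eqref{lower}, one cannot take $\eps=0$ in \eqref{lossless}, and one cannot take $C_*<1$. We do not obtain $C_*=1$, and on the square two-dimensional torus \eqref{HK} is stronger than our result. After rescaling, Theorem \ref{thm1} says that data of unit frequency on a torus of size $\lambda$ obey the Euclidean estimate up to time $\lambda^{2-\eps}$, although they cross the torus in time $\lambda$.

Our starting point is the method of Xi and Zhang \cite{XZ} for the critical $L^4$ restriction of eigenfunctions to geodesics. It comes from Sogge \cite{So} and Bourgain \cite{B91}, and a related argument on tori appears in \cite{B93}. Large values are estimated by a $TT^*$ argument, with a local estimate for nearby pieces and a pointwise kernel bound for distant ones. Small values are discarded by Chebyshev's inequality and an $L^2$ bound. For \eqref{K}, no fixed range of small values can be discarded: a wave focusing with frequencies in \emph{any} cube of side at least $T^{-1/2}$ has $L^p$ norm comparable to the $L^2$ norm of its data. We therefore run the argument at each height, on frequency cubes adapted to that height. This works for superpositions of focusing waves with controlled coefficients. The main new step is an iteration that reduces general data to such superpositions, in which the constants do not grow with the number of scales.

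The article has two further sections. Section 2 treats data with frequencies in one cube. There we prove a local estimate and use it to bound the large values of the solution. Section 3 treats general data. We first estimate superpositions of focusing waves, then carry out the iteration and deduce both theorems. The proof of one lemma is deferred to the end.

We write $X\lesssim Y$ if $X\le CY$, where $C$ may depend on $d$, $\Gamma$ and any parameters shown as subscripts. We abbreviate $\|f\|=\|f\|_{L^2(\T)}$, and $L^r(J)=L^r(J\times\T)$ for $J\subset\R$. We also fix a real function $\rho\in\mathcal S(\R)$ with $\rho\ge1$ on $[-2,2]$ and $\operatorname{supp}\hat\rho\subset[-1/2,1/2]$.

\section{Data with frequencies in one cube}
Let $\Lambda=\{k\in\R^d:k\cdot\Gamma\subset2\pi\mathbb Z\}$. For $f=\sum_{k\in\Lambda}a_ke^{ik\cdot x}$ we write
\[Uf(t,x)=e^{it\Delta}f(x)=\sum_{k\in\Lambda}a_ke^{i(k\cdot x-t|k|^2)}.\]
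The \emph{spectrum} of $f$ is the set of $k$ with $a_k\ne0$, and $P_Ef$ is the sum of the terms with $k\in E$. By Galilean invariance, translating the spectrum by an element of $\Lambda$ does not change the norms of $Uf$ in $L^r(J)$.

A \emph{dyadic cube} is a set $M(\nu+[0,1)^d)$ with $\nu\in\mathbb Z^d$ and $M\in\{1,2,4,\dots\}$. The number of points of $\Lambda$ in a set is at most a constant times the volume of its unit neighbourhood. Hence, if $E$ is a union of dyadic cubes,
\begin{equation}\label{bern}
\|UP_Ef\|_{L^\infty}\lesssim|E|^{1/2}\|f\|.
\end{equation}
Since $p-2=4/d$, conservation of the $L^2$ norm gives
\begin{equation}\label{holder}
\|Uf(t)\|_{L^p(\T)}^p\le\|Uf(t)\|_{L^\infty(\T)}^{4/d}\|f\|^2.
\end{equation}
We measure how strongly a solution focuses during an interval $J$ by
\begin{equation}\label{B}
B_J(f)=\sup_{\tau\ \mathrm{dyadic}}|\tau|^{-1/2}\|UP_\tau f\|_{L^\infty(J)}.
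\end{equation}
By \eqref{bern}, $B_J(f)\lesssim\|f\|$. Two dyadic cubes are either nested or disjoint, so $B_J(P_\sigma f)\le B_J(f)$ for every dyadic cube $\sigma$.

\subsection{A local Strichartz estimate}
A \emph{bump at scale} $M\ge1$ is a function $\psi(\xi)=\psi_0((\xi-\xi_0)/M)$, with $\psi_0$ in a fixed bounded subset of $C_0^\infty(\R^d)$. Put
\[\mathcal K(t,x)=\int e^{i(x\cdot\xi-t|\xi|^2)}\psi(\xi)\,d\xi.\]
The Euclidean dispersive estimate gives $|\mathcal K|\lesssim|t|^{-d/2}$. Integration by parts gives, for every $j$,
\begin{equation}\label{speed}
|\mathcal K(t,x)|\lesssim_jM^d\big(M|x-2t\xi_0|\big)^{-j}\qquad\text{if }|x-2t\xi_0|\ge CM|t|.
\end{equation}
There are $O((1+M|t|)^d)$ points $\gamma\in\Gamma$ with $|x+\gamma-2t\xi_0|\le1+CM|t|$. By \eqref{speed}, the other values $\mathcal K(t,x+\gamma)$ sum to $O(1)$. Poisson summation therefore yields
\begin{equation}\label{kernel}
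\Big|\sum_{k\in\Lambda}\psi(k)e^{i(k\cdot x-t|k|^2)}\Big|\lesssim\big(|t|^{-1/2}+M|t|^{1/2}\big)^d,\qquad t\ne0.
\end{equation}

We need two Euclidean results.

\begin{lemma}[\cite{Str}, \cite{Tao}]\label{euclid}
We have $\|e^{it\Delta}f\|_{L^p(\R^{1+d})}\lesssim\|f\|_{L^2(\R^d)}$. Moreover, let $q>\frac{d+3}{d+1}$, and suppose that $\hat f_1,\hat f_2$ are supported in cubes that lie in $\{|\xi|\le EM\}$ and are at distance at least $M/2$ from each other. Then
\[\|e^{it\Delta}f_1\,e^{it\Delta}f_2\|_{L^q(\R^{1+d})}\lesssim_{q,E}M^{d-\frac{d+2}q}\|f_1\|_{L^2(\R^d)}\|f_2\|_{L^2(\R^d)}.\]
\end{lemma}

Fix $q$ with $\frac{d+3}{d+1}<q<\frac p2$, and put $\vartheta=p-2q$. Then $0<\vartheta<\min(2,4/d)$. The first part of the next lemma is \eqref{BGT}. The second is a local form of the refined Strichartz inequality (compare \cite{BV}), which we prove by the broad--narrow argument of Bourgain and Guth \cite{BG}.

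\begin{lemma}\label{local}
Let $h$ have spectrum in a cube of side $M\ge1$, and let $J$ be an interval with $|J|\le M^{-1}$. Then
\begin{equation}\label{loc1}
\|Uh\|_{L^p(J)}\lesssim\|h\|.
\end{equation}
If the cube is dyadic and $|J|\le\Theta M^{-2}$ with $1\le\Theta\le M$, then for every $\eps>0$,
\begin{equation}\label{loc2}
\|Uh\|_{L^p(J)}^p\lesssim_\eps\Theta^\eps B_J(h)^\vartheta\|h\|^{p-\vartheta}.
\end{equation}
\end{lemma}

\begin{proof}
By time translation we may assume that $0\in J$. Suppose first that $h$ has spectrum in a cube $\tau\subset\{|\xi|\le EM'\}$ of side $M'$, where $1\le M'\le M$. Let $\psi$ be a bump at scale $M'$ that equals $1$ on $\tau$ and is supported in the concentric cube $\frac32\tau$. Regarding $h$ as a periodic function, we have $Uh(t)=(2\pi)^{-d}\mathcal K(t,\cdot)*h$. By \eqref{speed}, for $t\in J$ and $x$ in a fixed bounded fundamental domain,
\begin{equation}\label{transfer}
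Uh=e^{it\Delta}\tilde h+O_E\big(M'^{-10d}\|h\|\big),\qquad\tilde h=\psi(-i\nabla)\big(1_{\{|x|\le C_E\}}h\big).
\end{equation}
Here $\|\tilde h\|_{L^2(\R^d)}\lesssim_E\|h\|$. Galilean invariance, \eqref{transfer} and Lemma \ref{euclid} give \eqref{loc1}.

For \eqref{loc2}, write $u_\tau=UP_\tau h$ and $B=B_J(h)$, and let $E$ be a large power of $2$. Consider a dyadic cube $\sigma$ of side $EM'\le M$ and its dyadic subcubes of side $M'$. Write $\tau\not\sim\tau'$ if two of these have disjoint closures. For such a pair, the same transference and the bilinear part of Lemma \ref{euclid} give
\[\|u_\tau u_{\tau'}\|_{L^q(J)}\lesssim_EM'^{\,d-\frac{d+2}q}\|P_\sigma h\|^2.\]
Also $|u_\tau u_{\tau'}|\le B^2M'^d$ on $J\times\T$. As $dp/2=d+2$, the powers of $M'$ cancel when we combine the two bounds:
\begin{equation}\label{broad}
\|u_\tau u_{\tau'}\|_{L^{p/2}(J)}^{p/2}\lesssim_EB^\vartheta\|P_\sigma h\|^{2q}.
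\end{equation}
At each point, separating the subcubes that touch the one with largest $|u_\tau|$ from the others shows that
\[|u_\sigma|\le3^d\max_\tau|u_\tau|+E^d\max_{\tau\not\sim\tau'}|u_\tau u_{\tau'}|^{1/2}.\]
Hence, with $C_1$ depending only on $d$,
\[\|u_\sigma\|_{L^p(J)}^p\le C_1\sum_\tau\|u_\tau\|_{L^p(J)}^p+C_EB^\vartheta\|P_\sigma h\|^{2q}.\]
Iterate this $n$ times, starting from the given cube, where $n$ is the largest integer with $E^n\le\Theta^{1/2}$. Since $2q\ge2$, the last terms from each generation sum to at most $C_EB^\vartheta\|h\|^{2q}$. The final cubes have side at most $EM\Theta^{-1/2}$, so for them \eqref{holder} gives
\[\sum_\tau\|u_\tau\|_{L^p(J)}^p\le E^2B^{4/d}\|h\|^2\lesssim_EB^\vartheta\|h\|^{2q}.\]
Thus $\|Uh\|_{L^p(J)}^p\lesssim_E(2C_1)^nB^\vartheta\|h\|^{2q}$. If $E$ is large enough, then $(2C_1)^n\le\Theta^\eps$.
\end{proof}

\subsection{An estimate for large values}
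On the set where the solution is close to the largest size allowed by \eqref{bern}, Lemma \ref{local} extends to much longer intervals. The proof follows that of \cite[Proposition 1]{XZ}. As in Blair and Sogge \cite{BS}, we choose the dual function so as to get a strong type bound directly.

\begin{proposition}\label{high}
There is a constant $C_0=C_0(\Gamma)\ge1$ with the following property. Let $0<\kappa\le1$ and $M\ge\Theta\ge C_0\kappa^{-4}$, and let $I$ be an interval with $|I|\le\Theta^{-1}$. Suppose that $h$ has spectrum in a dyadic cube of side $M$ and that $\|h\|\le1$. Put
\[X=\{(t,x)\in I\times\T:|Uh(t,x)|\ge\kappa M^{d/2}\}.\]
Then
\begin{equation}\label{high1}
\int_X|Uh|^p\lesssim\|h\|^2,
\end{equation}
and for every $\eps>0$,
\begin{equation}\label{high2}
\int_X|Uh|^p\lesssim_\eps\big(\Theta^\eps B_I(h)^\vartheta\big)^{1-\frac2p}\|h\|^2.
\end{equation}
\end{proposition}

\begin{proof}
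Let $\ell=\Theta M^{-2}$, so that $\ell\le M^{-1}$. Put
\[J_j=I\cap[j\ell,(j+1)\ell),\qquad X_j=X\cap(J_j\times\T),\qquad a_j=\|Uh\|_{L^p(X_j)}.\]
We claim that
\begin{equation}\label{S}
S:=\sum_ja_j^2\lesssim\|h\|^2.
\end{equation}
Since $\int_X|Uh|^p\le S\sup_ja_j^{p-2}$, both assertions follow from \eqref{S} and Lemma \ref{local}.

For those $j$ with $a_j\ne0$, set $F_j=a_j^{2-p}|Uh|^{p-2}Uh\cdot1_{X_j}$. Then
\[\langle Uh,F_j\rangle=a_j^2,\qquad\|F_j\|_{L^{p'}}=a_j,\qquad\|F_j\|_{L^1}\le\kappa^{-1}M^{-d/2}a_j^2.\]
Let $\psi$ be a real bump at scale $M$ equal to $1$ on the cube, and let $V=U\psi(-i\nabla)$. Since $Vh=Uh$, the Cauchy--Schwarz inequality gives
\[S^2\le\|h\|^2\Big\|\sum_jV^*F_j\Big\|^2=\|h\|^2(\mathrm I+\mathrm{II}).\]
Here $\mathrm I$ is the sum of $\langle V^*F_j,V^*F_{j'}\rangle$ over $|j-j'|\le1$, and $\mathrm{II}$ is the sum over the other pairs.

The dual form of \eqref{loc1} gives $\|V^*F_j\|\lesssim a_j$, so $|\mathrm I|\lesssim S$. In $\mathrm{II}$, the two times satisfy $\Theta M^{-2}\le|t-s|\le\Theta^{-1}$. There \eqref{kernel} bounds the kernel of $VV^*$ by $CM^d\Theta^{-1/2}$. Therefore
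\[|\mathrm{II}|\le CM^d\Theta^{-1/2}\Big(\sum_j\|F_j\|_{L^1}\Big)^2\le C\kappa^{-2}\Theta^{-1/2}S^2\le\tfrac12S^2,\]
provided $C_0$ is large. As $\|h\|\le1$, we obtain $S^2\le C\|h\|^2S+\frac12S^2$, which proves \eqref{S}.
\end{proof}

\section{General data}
\subsection{Some reductions}
After translating the spectrum and increasing $\lambda$ by a bounded factor, we may assume that $\lambda$ is a power of $2$ and that the data lie in the finite-dimensional space
\[\mathcal H=\{f:f\text{ has spectrum in }[0,\lambda)^d\}.\]

Let $\Dec(\lambda)\ge1$ be the least constant for which the following holds. Whenever $\tau$ ranges over the dyadic cubes in $[0,\lambda)^d$ of some side $M$, and $F_\tau\in\mathcal S(\R^{1+d})$ has Fourier support in
\[\{(\omega,\xi):\xi\in3\tau,\ |\omega+|\xi|^2|\le2M^2\},\]
we have
\[\Big\|\sum_\tau F_\tau\Big\|_{L^p(\R^{1+d})}\le\Dec(\lambda)\Big(\sum_\tau\|F_\tau\|_{L^p(\R^{1+d})}^2\Big)^{1/2}.\]
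After parabolic rescaling this is $\ell^2$ decoupling for the paraboloid. Using $3\tau$ in place of $\tau$ only affects constants, as one sees by splitting the cubes into $3^d$ classes.

\begin{lemma}[\cite{BD}, \cite{GMW}]\label{dec}
For every $d\ge1$ and $\eps>0$ we have $\Dec(\lambda)\lesssim_\eps\lambda^\eps$. For $d=1$ we have $\Dec(\lambda)\lesssim(\log\lambda)^C$ with an absolute constant $C$.
\end{lemma}

Suppose that $f_\tau$ has spectrum in $2\tau$, and that $w\in\mathcal S(\R)$ has Fourier support in $[-M^2,M^2]$. Take $F_\tau=w(t)\chi(\eta x)Uf_\tau$, where $0\ne\hat\chi\in C_0^\infty$, and let $\eta\to0$. This gives the periodic form
\begin{equation}\label{perdec}
\Big\|w\sum_\tau Uf_\tau\Big\|_{L^p(\R)}\le\Dec(\lambda)\Big(\sum_\tau\|w\,Uf_\tau\|_{L^p(\R)}^2\Big)^{1/2}.
\end{equation}
With $M=1$ and $w$ a translate of $\rho$, \eqref{perdec} and \eqref{bern} yield
\begin{equation}\label{global}
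\|Uf\|_{L^p(J)}\lesssim\Dec(\lambda)\|f\|,\qquad f\in\mathcal H,\quad|J|\le1.
\end{equation}

Put $D=\Dec(\lambda)\log\lambda$. Both theorems will follow from the estimate
\begin{equation}\label{goal}
\|Uf\|_{L^p([0,T])}\lesssim(1+T^cD^2)\|f\|,\qquad f\in\mathcal H,\quad0<T\le1.
\end{equation}
To prove it, let $R$ be a power of $2$ with $R\ge\max(D,R_0)$, where $R_0=R_0(\Gamma)$ is sufficiently large. We set
\begin{equation}\label{param}
H=R^{12(d+12)},\qquad\Theta=H^{2d(d+1)+1},\qquad\delta=\Theta^{-3},\qquad I=[-\delta,\delta].
\end{equation}
From now on $B=B_I$.

For a dyadic cube $\tau\subset[0,\lambda)^d$ and a point $z=(s,y)\in I\times\T$, define the \emph{atom}
\[\phi_{\tau,z}(x)=|\T|^{-1}|\tau|^{-1/2}\sum_{k\in\tau\cap\Lambda}e^{i(k\cdot(x-y)+s|k|^2)}.\]
Its evolution focuses at $z$. We call the side of $\tau$ the \emph{width} of the atom, and $s$ its \emph{time}. We have $\|\phi_{\tau,z}\|\lesssim1$ and
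\[\langle f,\phi_{\tau,z}\rangle=|\tau|^{-1/2}UP_\tau f(z).\]
Moreover, for dyadic $\sigma\subset\tau$,
\begin{equation}\label{restrict}
P_\sigma\phi_{\tau,z}=(|\sigma|/|\tau|)^{1/2}\phi_{\sigma,z}.
\end{equation}
Thus $B(f)=\sup_\phi|\langle f,\phi\rangle|$ for $f\in\mathcal H$, and $B$ is a norm on $\mathcal H$. Let $A$ be the dual norm. The atoms form a compact subset of $\mathcal H$, so the unit ball of $A$ is their absolutely convex hull. Consequently, each $g\in\mathcal H$ is a finite sum
\begin{equation}\label{atomic}
g=\sum_ic_i\phi_i,\qquad\sum_i|c_i|\le A(g),
\end{equation}
in which the $\phi_i$ are atoms.

Splitting a function into parts controlled by a pair of dual norms is a familiar device in additive combinatorics; see Gowers \cite{Go}. We need a version that does not increase the $L^2$ norm, because it will be applied about $\log\lambda$ times.

\begin{lemma}\label{split}
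Let $b>0$, and let $g$ have spectrum in a dyadic cube $\tau\subset[0,\lambda)^d$. Then $g=v+r$, where $v$ and $r$ have spectrum in $\tau$, and
\[B(r)\le b,\qquad\|v\|^2+\|r\|^2+2bA(v)\le\|g\|^2.\]
\end{lemma}

\begin{proof}
Let $r$ be the point of the closed convex set $\mathcal C=\{h\in\mathcal H:B(h)\le b\}$ nearest to $g$ in $L^2$, and put $v=g-r$. We have $P_\tau r\in\mathcal C$ and $\|g-P_\tau r\|\le\|g-r\|$, so $r=P_\tau r$ by uniqueness. The nearest point satisfies $\operatorname{Re}\langle v,h-r\rangle\le0$ for all $h\in\mathcal C$. Taking the supremum over $h$ gives $bA(v)\le\operatorname{Re}\langle v,r\rangle$. Now expand $\|v+r\|^2$.
\end{proof}

\subsection{Superpositions of atoms}
Put $c_0=\frac\vartheta2(1-\frac2p)$, so that $0<c_0<\min(1,4/d)$.

\begin{proposition}\label{struct}
Let $g\in\mathcal H$ satisfy $\|g\|\le1$ and $A(g)\le R^2$. Then
\begin{equation}\label{struct1}
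\|Ug\|_{L^p(I)}\lesssim1.
\end{equation}
If in addition $B(g)\le R^{-1}$, then
\begin{equation}\label{struct2}
\|Ug\|_{L^p(I)}^p\lesssim DR^{-c_0}.
\end{equation}
\end{proposition}

The triangle inequality in \eqref{atomic} would lose a factor $R^2$. We avoid this loss with the next lemma. It says that, outside a negligible set, values of a given size come from a single frequency cube adapted to that size.

\begin{lemma}\label{narrow}
Let $g\in\mathcal H$ satisfy $A(g)\le R^2$. Let $\mu\ge\Theta$ be a power of $2$, put $\alpha=\mu^{d/2}$, and let $\sigma$ range over the dyadic cubes of side $M=H^{d+1}\mu$. There is a set $Z\subset I\times\T$ with $\alpha^p|Z|\lesssim R^{-d-4}$ such that
\[|Ug|\le2^d\max_\sigma|UP_\sigma g|+\frac\alpha2\qquad\text{on }(I\times\T)\setminus Z.\]
\end{lemma}

The proof of Lemma \ref{narrow} is given in Section \ref{lemmas}.

\begin{proof}[Proof of Proposition \ref{struct}]
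Define $k_0$ by $R^{k_0}=\Theta$. For integers $k\ge k_0$, put
\[\alpha_k=R^{kd/2},\qquad M_k=H^{d+1}R^k,\qquad X_k=\{z\in I\times\T:\alpha_k<|Ug(z)|\le\alpha_{k+1}\}.\]
By \eqref{bern}, only $O(\log\lambda)$ of the sets $X_k$ are nonempty, and $\log\lambda\le D\le R$.

The part of $I\times\T$ where $|Ug|\le\alpha_{k_0}$ contributes at most $\alpha_{k_0}^{4/d}|I|=2\Theta^2\delta\le R^{-1}$ to $\int|Ug|^p$. Let $Z_k$ be the set given by Lemma \ref{narrow} for $\mu=R^k$. Then
\[\int_{X_k\cap Z_k}|Ug|^p\le R^{d+2}\alpha_k^p|Z_k|\lesssim R^{-2}.\]
On $X_k\setminus Z_k$ we have $\alpha_k<|Ug|\le2^{d+1}\max_\sigma|UP_\sigma g|$. Hence
\begin{equation}\label{reduced}
\|Ug\|_{L^p(I)}^p\lesssim R^{-1}+\sum_k\sum_\sigma\int_{Y_{k,\sigma}}|UP_\sigma g|^p,
\end{equation}
where $k$ runs over the indices with $X_k\ne\emptyset$, the cubes $\sigma$ have side $M_k$, and
\[Y_{k,\sigma}=\{z\in I\times\T:|UP_\sigma g(z)|\ge2^{-d-1}\alpha_k\}.\]
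Put $\kappa=2^{-d-2}H^{-d(d+1)/2}$, so that $\kappa M_k^{d/2}=2^{-d-2}\alpha_k$. By \eqref{param}, the hypotheses of Proposition \ref{high} on $\kappa$, $\Theta$, $M_k$ and $I$ hold when $R_0$ is large.

Suppose that $B(g)\le R^{-1}$. Apply \eqref{high2} to $P_\sigma g$, with $\eps=\eps(d)$ chosen so that $\Theta^\eps=R^{\vartheta/2}$. The corresponding integral in \eqref{reduced} is $O(R^{-c_0}\|P_\sigma g\|^2)$. Summing over $\sigma$, and then over the $O(D)$ values of $k$, proves \eqref{struct2}.

For \eqref{struct1}, the sum over $k$ must cost nothing. Let $\mathcal S_k$ be the family of cubes $\sigma$ with $Y_{k,\sigma}\ne\emptyset$, and let $\Omega_k$ be their union. By \eqref{bern}, each $\sigma\in\mathcal S_k$ satisfies $\|P_\sigma g\|^2\gtrsim H^{-d(d+1)}$. Hence $\#\mathcal S_k\lesssim H^{d(d+1)}$ and
\[|\Omega_k|\lesssim H^{2d(d+1)}R^{kd}.\]
Define the integer $m$ by $R^m=H^{2d+3}$. It depends only on $d$. The set $\Omega_k^-=\bigcup_{l\le k-m}\Omega_l$ has volume $O(H^{-d}R^{kd})$, so \eqref{bern} gives
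\[|UP_{\sigma\cap\Omega_k^-}g|\le CH^{-d/2}\alpha_k\le2^{-d-2}\alpha_k.\]
For $\sigma\in\mathcal S_k$, put $h_{k,\sigma}=P_{\sigma\setminus\Omega_k^-}g$. On $Y_{k,\sigma}$ we then have
\[|Uh_{k,\sigma}|\ge\tfrac12|UP_\sigma g|\ge\kappa M_k^{d/2}.\]
By \eqref{high1},
\[\sum_k\sum_\sigma\int_{Y_{k,\sigma}}|UP_\sigma g|^p\lesssim\sum_k\sum_{\sigma\in\mathcal S_k}\|h_{k,\sigma}\|^2=\sum_k\|P_{\Omega_k\setminus\Omega_k^-}g\|^2.\]
If $l$ is the least index with $\xi\in\Omega_l$, then $\xi$ can lie in $\Omega_k\setminus\Omega_k^-$ only for $l\le k<l+m$. The last sum is therefore at most $m$, and \eqref{struct1} follows.
\end{proof}

\subsection{Proof of Theorems \ref{thm1} and \ref{thm2}}
We first show that for $f\in\mathcal H$,
\begin{equation}\label{step}
\|Uf\|_{L^p([0,\delta^2])}\lesssim\big(1+D^2R^{-c_0/p}\big)\|f\|.
\end{equation}
Put $L=\delta^{-1}$. If $\lambda\le L$, then \eqref{step} follows from \eqref{bern} and \eqref{holder}. So assume that $\lambda=2^{j_*}L$ with $j_*\ge1$. For $0\le j\le j_*$, let $\mathcal Q_j$ be the family of dyadic cubes of side $2^jL$ in $[0,\lambda)^d$.

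We construct functions $g_0,\dots,g_{j_*+1}$, starting with $g_0=f$. Given $g_j$ and $\tau\in\mathcal Q_j$, apply Lemma \ref{split} to $P_\tau g_j$ with $b=R^{-1}\|P_\tau f\|$. This gives
\[P_\tau g_j=v_\tau+r_\tau.\]
If $P_\tau f=0$, we take both terms to be zero. Then set
\[g_{j+1}=\sum_{\tau\in\mathcal Q_j}v_\tau,\qquad r_j=\sum_{\tau\in\mathcal Q_j}r_\tau.\]
By Lemma \ref{split}, orthogonality and induction on $j$, we have $\|P_\tau g_j\|\le\|P_\tau f\|$ for all $\tau\in\mathcal Q_j$. Consequently
\begin{equation}\label{bounds}
\|v_\tau\|,\ \|r_\tau\|\le\|P_\tau f\|,\qquad A(v_\tau)\le R\|P_\tau f\|,\qquad B(r_\tau)\le R^{-1}\|P_\tau f\|.
\end{equation}
When $j\ge1$, the function $P_\tau g_j$ is the sum of the $v_{\tau'}$ over the $2^d$ children $\tau'$ of $\tau$. Therefore
\begin{equation}\label{Ar}
A(r_\tau)\le A(v_\tau)+\sum_{\tau'}A(v_{\tau'})\le(1+2^d)R\|P_\tau f\|\le R^2\|P_\tau f\|.
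\end{equation}
We arrive at the decomposition
\begin{equation}\label{decomp}
f=g_{j_*+1}+\sum_{j=0}^{j_*}r_j.
\end{equation}
Since $\mathcal Q_{j_*}$ consists of one cube, \eqref{bounds} and \eqref{struct1} give
\begin{equation}\label{structured}
\|Ug_{j_*+1}\|_{L^p(I)}\lesssim\|f\|.
\end{equation}

To estimate the remainders, let $w(t)=\rho(t/\delta^2)$. We claim that for $0\le j\le j_*$ and $\tau\in\mathcal Q_j$,
\begin{equation}\label{rem}
\|w\,Ur_\tau\|_{L^p(\R)}\lesssim DR^{-c_0/p}\|P_\tau f\|.
\end{equation}

Let $j=0$. By \eqref{bounds}, $|Ur_\tau|\le R^{-1}L^{d/2}\|P_\tau f\|$ for $t\in I$. By \eqref{bern}, $|Ur_\tau|\lesssim L^{d/2}\|P_\tau f\|$ for all $t$. We also have $\int|w|^p\lesssim\delta^2$ and $\int_{\R\setminus I}|w|^p\lesssim\delta^3$. Since $\delta L=1$, \eqref{holder} gives
\[\|w\,Ur_\tau\|_{L^p(\R)}^p\lesssim(R^{-4/d}+\delta)\|P_\tau f\|^p,\]
which implies \eqref{rem}.

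Let $j\ge1$. By \eqref{bounds} and \eqref{Ar}, we may apply \eqref{struct2} to $r_\tau/\|P_\tau f\|$. Outside $I$ we have $|w(t)|\lesssim\delta(1+|t|)^{-2}$, and there we use \eqref{global} on unit intervals. This gives
\[\|w\,Ur_\tau\|_{L^p(\R)}\lesssim\big((DR^{-c_0})^{1/p}+\delta D\big)\|P_\tau f\|,\]
and \eqref{rem} follows again.

The Fourier support of $w$ lies in $[-L^2,L^2]$, so \eqref{perdec} applies to each family $\mathcal Q_j$. With \eqref{rem}, it gives
\[\|Ur_j\|_{L^p([0,\delta^2])}\lesssim\Dec(\lambda)\,DR^{-c_0/p}\|f\|.\]
There are $O(\log\lambda)$ values of $j$. Summing over them, and using \eqref{decomp} and \eqref{structured}, we obtain \eqref{step}.

Next we deduce \eqref{goal}. By \eqref{param}, $\delta^2=R^{-n}$ for an integer $n=n(d)$. Put $c=c_0/(pn)$. Given $0<T\le1$, let $R\ge1$ be the largest power of $2$ with $R^{-n}\ge T$, so that $R^{-1}<2T^{1/n}$. If $R\ge\max(D,R_0)$, then \eqref{goal} follows from \eqref{step}. Otherwise $T^c\ge T^{1/n}\gtrsim D^{-1}$, and \eqref{goal} follows from \eqref{global}.

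By Lemma \ref{dec}, $D^2\lesssim_\eps\lambda^\eps$, which proves \eqref{main}. Applying \eqref{main} with $c\eps$ in place of $\eps$ gives \eqref{lossless}. The mixed norm bounds follow by interpolating \eqref{lossless} with the conservation of the $L^2$ norm. When $d=1$, Lemma \ref{dec} gives $D^2\lesssim(\log\lambda)^{C'}$ with an absolute constant $C'$, and Theorem \ref{thm2} holds with $C_*=C'/c$. \qed

\subsection{Proof of Lemmas}\label{lemmas}
It remains to prove Lemma \ref{narrow}. We need two auxiliary estimates. The first says that an atom does not refocus appreciably during $I$. Its proof uses no arithmetic property of $\Gamma$.

\begin{lemma}\label{tail}
Let $\phi$ be an atom of width $M$ and time $s$, and put
\[J'=\{t\in I:|t-s|\ge HM^{-2}\}.\]
Then $\|U\phi\|_{L^p(J')}\lesssim DH^{-1/12}$.
\end{lemma}

\begin{proof}
Let $\tau$ be the cube of $\phi$. After a translation, $\phi$ focuses at the origin, and we must consider the times $HM^{-2}\le|t|\le2\delta$. If there are any such times, then $M\gtrsim H$.

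Choose a smooth function $0\le\chi\le1$ supported in $\tau$, equal to $1$ at distance at least $H^{-1/4}M$ from $\partial\tau$, with derivatives of order $j$ of size $O_j((H^{-1/4}M)^{-j})$. The function $\phi'=\chi(-i\nabla)\phi$ satisfies $\|\phi-\phi'\|\lesssim H^{-1/8}$. By \eqref{global}, it suffices to estimate $U\phi'$.

The relevant times are covered by $O(\log\lambda)$ sets $\{t_0\le|t|\le2t_0\}$ with $HM^{-2}\le t_0\le2\delta$. Fix one of them, and choose a power $M_0$ of $2$ with
\[H^{1/2}\le M_0^2t_0<4H^{1/2}.\]
Then $1\le M_0\le2H^{-1/4}M$. A smooth partition of unity, indexed by the dyadic cubes $\tau'\subset\tau$ of side $M_0$, gives
\[\phi'=(M_0/M)^{d/2}\sum_{\tau'}\varphi_{\tau'}.\]
Here the Fourier coefficients of $M_0^{d/2}\varphi_{\tau'}$ are the values of a bump at scale $M_0$ supported in $2\tau'$. Thus $\|\varphi_{\tau'}\|\lesssim1$. By \eqref{holder} and \eqref{kernel},
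\[\|U\varphi_{\tau'}(t)\|_{L^p(\T)}^p\lesssim M_0^{-2}t^{-2}+M_0^2t^2.\]
Let $w(t)=(t/t_0)\rho(t/t_0)$. This weight vanishes at $t=0$, so the singularity is integrable against $|w|^p$, and
\[\|w\,U\varphi_{\tau'}\|_{L^p(\R)}^p\lesssim(M_0^2t_0)^{-1}+M_0^2t_0^3\lesssim H^{-1/2}+H^{1/2}\delta^2\lesssim H^{-1/2}.\]
Moreover, $|w|\ge1$ for $t_0\le|t|\le2t_0$, and $\hat w$ is supported in $[-M_0^2,M_0^2]$. There are $(M/M_0)^d$ cubes $\tau'$. Hence \eqref{perdec} bounds the $L^p$ norm of $U\phi'$ over these times by $C\Dec(\lambda)H^{-1/(2p)}$. Since $p\le6$, summing over $t_0$ completes the proof.
\end{proof}

The second estimate is a standard short time bilinear bound, of the kind found in \cite{B93} and \cite{Ha}.

\begin{lemma}\label{bilinear}
Let $f$ and $f'$ have spectra in cubes of side at most $M_1$, where $M_1\ge1$. Suppose that the cubes are at distance at least $M_2>0$ from each other. Then for every interval $J$,
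\[\|Uf\,Uf'\|_{L^2(J)}^2\lesssim M_1^{d-1}\big(|J|+M_2^{-1}\big)\|f\|^2\|f'\|^2.\]
\end{lemma}

\begin{proof}
We may take $J=[0,\ell]$. Let $a_k$ and $a_k'$ be the Fourier coefficients of $f$ and $f'$. By Plancherel's theorem in $x$, the left side is at most a constant times
\[\sum_{\xi\in\Lambda}\int\rho(t/\ell)^2\Big|\sum_ka_ka'_{\xi-k}e^{-2it|k-\xi/2|^2}\Big|^2dt.\]
Expand the square. The Fourier transform of $\rho(t/\ell)^2$ is $O(\ell)$ and is supported in $[-1/\ell,1/\ell]$. By Schur's test, the expression is $O(\ell\nu\|f\|^2\|f'\|^2)$. Here $\nu$ is the largest number of $k$ with $a_ka'_{\xi-k}\ne0$ for which $|k-\xi/2|^2$ lies in a given interval of length $1/\ell$.

Such $k$ satisfy $|k-\xi/2|\ge M_2/2$. They therefore lie in the intersection of a cube of side $M_1$ with a spherical shell of thickness $O((\ell M_2)^{-1})$. Estimating the volume of the unit neighbourhood of this set gives $\nu\lesssim M_1^{d-1}(1+(\ell M_2)^{-1})$.
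\end{proof}

\begin{proof}[Proof of Lemma \ref{narrow}]
Write $g=\sum_ic_i\phi_i$ as in \eqref{atomic}, so that $\sum_i|c_i|\le R^2$. Let $m_i$ and $s_i$ be the width and the time of $\phi_i$. Call $\phi_i$ \emph{narrow} if $m_i<\mu/H$, \emph{wide} if $m_i>H\mu$, and \emph{intermediate} otherwise. Let $g'$ be the part of the sum formed by the intermediate atoms. Define
\[\phi_i^*=|U\phi_i|+\max_\sigma|UP_\sigma\phi_i|,\qquad G_1=\sum_{\mathrm{narrow}}|c_i|\phi_i^*,\qquad G_2=\sum_{\mathrm{wide}}|c_i|\phi_i^*.\]
Also put
\[G_3=\sum_{i,j}|c_ic_j|\,|U\phi_i\,U\phi_j|,\]
where the sum runs over pairs of intermediate atoms whose cubes are at distance at least $M$.

The cube of each intermediate atom lies in a single $\sigma$. Divide the cubes $\sigma=M(\nu+[0,1)^d)$ into $2^d$ classes according to $\nu$ modulo $2$. Distinct cubes in one class are at distance at least $M$. For nonnegative numbers $x_\sigma$,
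\[\sum_\sigma x_\sigma\le\max_\sigma x_\sigma+\Big(\sum_{\sigma\ne\sigma'}x_\sigma x_{\sigma'}\Big)^{1/2}.\]
Applying this in each class gives $|Ug'|\le2^d\big(\max_\sigma|UP_\sigma g'|+G_3^{1/2}\big)$. Both $|U(g-g')|$ and $|UP_\sigma(g-g')|$ are at most $G_1+G_2$. Therefore
\begin{equation}\label{pointwise}
|Ug|\le2^d\max_\sigma|UP_\sigma g|+2^{d+1}\big(G_1+G_2+G_3^{1/2}\big).
\end{equation}
Put $\eta=2^{-d-4}$. We show that each of $G_1$, $G_2$ and $G_3^{1/2}$ is at most $\eta\alpha$ outside an acceptable set. All sets below are subsets of $I\times\T$. Note that
\[\alpha^{p-2}=\mu^2,\qquad\alpha^{p-4}=\mu^{2-d},\qquad D\le R.\]

\emph{Narrow atoms.} By \eqref{bern}, $G_1\le CR^2H^{-d/2}\alpha\le\eta\alpha$ everywhere.

\emph{Wide atoms.} Let $J_i=\{t:|t-s_i|\le H^{-1}\mu^{-2}\}$. Bounding the maximum in $\phi_i^*$ by the $\ell^2$ sum, we get
\[\|\phi_i^*\|_{L^2(J_i)}^2\lesssim|J_i|\lesssim H^{-1}\mu^{-2}.\]
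If $m_i\le M$, then each $P_\sigma\phi_i$ is either $\phi_i$ or zero. If $m_i>M$, then by \eqref{restrict} each nonzero $P_\sigma\phi_i$ is a multiple of an atom of width $M$ and time $s_i$, and the squares of the multipliers sum to at most $1$. All these atoms have width at least $H\mu$, so Lemma \ref{tail} applies to them on $I\setminus J_i$. Bounding the maximum by the $\ell^p$ sum gives
\[\|\phi_i^*\|_{L^p(I\setminus J_i)}\lesssim DH^{-1/12}.\]
Thus $G_2=G_2'+G_2''$, where
\[\|G_2'\|_{L^2(I)}\lesssim R^2H^{-1/2}\mu^{-1},\qquad\|G_2''\|_{L^p(I)}\lesssim R^3H^{-1/12}.\]
By Chebyshev's inequality,
\begin{equation}\label{G2}
\alpha^p|\{G_2>\eta\alpha\}|\lesssim R^4H^{-1}+\big(R^3H^{-1/12}\big)^p.
\end{equation}

\emph{Intermediate atoms.} Now let $J_i=\{t:|t-s_i|\le H^3\mu^{-2}\}$, and consider a pair $(i,j)$ occurring in $G_3$. Since $m_i\ge\mu/H$, Lemma \ref{tail}, \eqref{global} and H\"older's inequality give
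\[\|U\phi_i\,U\phi_j\|_{L^{p/2}(I\setminus J_i)}\lesssim D^2H^{-1/12}.\]
On $J_i$ we use Lemma \ref{bilinear} with $M_1=H\mu$ and $M_2=H^{d+1}\mu$. As $\mu\ge\Theta\ge H^{d+3}$, we find that
\[\|U\phi_i\,U\phi_j\|_{L^2(J_i)}^2\lesssim\mu^{d-2}\big(H^{d+2}\mu^{-1}+H^{-2}\big)\lesssim\mu^{d-2}H^{-1}.\]
Summing with the weights $|c_ic_j|$ and using Chebyshev's inequality as before, we obtain
\begin{equation}\label{G3}
\alpha^p|\{G_3>\eta^2\alpha^2\}|\lesssim R^8H^{-1}+\big(R^6H^{-1/12}\big)^{p/2}.
\end{equation}

Let $Z$ be the union of the sets in \eqref{G2} and \eqref{G3}. By \eqref{param}, $\alpha^p|Z|\lesssim R^8H^{-1/12}=R^{-d-4}$. Outside $Z$, the last term in \eqref{pointwise} is at most $3\cdot2^{d+1}\eta\alpha\le\alpha/2$. This proves the lemma.
\end{proof}

\begin{remark}
The size of the decoupling constant is used only in passing from \eqref{goal} to the theorems. In any dimension, the estimate is lossless for $T\le(\Dec(\lambda)\log\lambda)^{-2/c}$. A polylogarithmic bound for $\Dec(\lambda)$ in dimension $d$ therefore extends Theorem \ref{thm2} to all flat tori of that dimension.
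\end{remark}

\end{document}
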